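\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\den}[1]{[\![#1]\!]}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\GLK}{\mathsf{GL}_{\mathsf K}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\go}{\mathsf{go}}
\newcommand{\Ex}{\mathsf{Ex}}
\newcommand{\Go}{\mathsf{Go}}
\newcommand{\ok}{\mathsf{ok}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\ps}{\mathsf{pos}}
\newcommand{\Pick}{\mathrm{Pick}}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\Jump}{\mathrm{Jump}}
\newcommand{\Leaf}{\mathrm{Leaf}}
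\newcommand{\Body}{\mathrm{Body}}
\newcommand{\Call}{\mathrm{Call}}
\newcommand{\Reset}{\mathrm{Reset}}
\newcommand{\Watch}{\mathsf{Watch}}
\newcommand{\Free}{\mathsf{Free}}
\newcommand{\Move}{\mathsf{Move}}
\newcommand{\Both}{\mathsf{Both}}
\newcommand{\Root}{\mathsf{Root}}
\newcommand{\vc}{\operatorname{vec}}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Neg}{\mathrm{Neg}}
\newcommand{\opt}{\operatorname{opt}}

\title{Provability in Game Logic with Relational Actions\\ Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Game logic extends propositional dynamic logic by an operator that exchanges the roles of two players.
Provability in Parikh's calculus for game logic, with the standard normality axioms for relational atomic games, is shown to be undecidable.
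This holds for a fixed finite set of atomic games and formulas with two nested repetitions.
Yet validity is decidable, and the same induction principle completely axiomatizes both the weaker dynamic logic and the stronger modal $\mu$-calculus.

Every tile set is translated into a valid formula, which is provable if the tile set has no tiling and unprovable if it has a periodic tiling.
Consequently, the valid formulas that the calculus misses are not recursively enumerable, the length of proofs has no computable bound, and no computable translation makes the calculus equivalent to a decidable one.
The deductive equivalence of games and fixpoints in first-order logic therefore has no effective counterpart for this propositional calculus.
\end{abstract}

\section{Introduction}

Logics of programs reason about repetition with two principles: an axiom that unfolds a loop, and Park's rule that proves a property of the loop from an invariant.
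These principles are complete for propositional dynamic logic \cite{KP81} and for the modal $\mu$-calculus \cite{Koz83,Wal00}.
As validity in both logics is decidable \cite{FL79,SE89}, so is provability.
Parikh's game logic \cite{Par83} lies between the two.
It adds a second player to dynamic logic, and its calculus uses the same two principles.

In the first-order setting, Abou El Wafa and Platzer \cite{AP25} showed that game logic and the $\mu$-calculus have the same expressive and deductive power, so that proofs transfer in both directions.
Their translation stores control information in program variables.
Propositional game logic has no such variables and is less expressive than the $\mu$-calculus \cite{BGL07}.
Its deductive power has been much harder to determine.
Parikh conjectured completeness, and a proposed proof \cite{EHKMV19} relied on a cyclic system that turned out to be incomplete \cite{Klo23}.
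Completeness is known after the language is extended with sabotage \cite{AP24}.

This article shows that, for relational atomic games, there is no effective description of what the calculus fails to prove.
Relational atomic games are those of dynamic logic, and they include the assignments and differential equations of differential game logic \cite{Pla15}.
They are axiomatized by adding the two normality axioms of modal logic to Parikh's calculus $\GL$.
Provability in the resulting calculus $\GLK$ is undecidable.

The cause is that induction can only use invariants that are themselves formulas of game logic.
For a tile set $D$, a formula $\varphi_D$ is constructed which expresses, in effect, that two systems of least fixpoint equations have disjoint solutions.
An invariant for these systems has to carry one bit from each round of a loop to the next, and the only place to keep that bit is the current state.
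If some closed path in the grid ends in a state that is distinguishable from its start, then the two ends can store the bit.
A tile set without a tiling guarantees such defects within a bounded distance.
A periodic tiling yields a structure in which they never occur.

\subsubsection*{Contributions}
The main result is the undecidability of provability in $\GLK$ (Theorem~\ref{thm:main}).
It rules out a computable bound on proof length and every computable equivalence with a decidable calculus, even one that ignores the semantics (Corollary~\ref{cor:consequences}).
The proof has two parts.
One constructs invariants from the absence of a tiling.
The other constructs a nonstandard model of the calculus in which repetition is a least fixpoint among a restricted family of sets.
Since every $\varphi_D$ is valid in all neighborhood structures, incompleteness of both $\GL$ and $\GLK$ is a by-product.
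The construction of invariants uses the normality axioms, so the decidability of $\GL$ itself is not settled here.

\subsubsection*{Outline}
Section~\ref{sec:gl} recalls game logic and Section~\ref{sec:formula} defines $\varphi_D$.
Section~\ref{sec:provable} proves $\varphi_D$ when $D$ has no tiling.
Section~\ref{sec:model} builds a countermodel from a periodic tiling, and Section~\ref{sec:fixpoints} shows that the calculus is sound for it.
Section~\ref{sec:main} combines these results and Section~\ref{sec:related} discusses related work.

\subsubsection*{Overview}
Table~\ref{tab:overview} places the result among the neighboring logics.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Logic} & \textbf{Validity} & \textbf{Provability}\\
\midrule
Propositional dynamic logic & decidable & decidable \cite{FL79,KP81}\\
Game logic & decidable & undecidable (Theorem~\ref{thm:main})\\
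Modal $\mu$-calculus & decidable & decidable \cite{SE89,Wal00}\\
\bottomrule
\end{tabular}
\caption{Three logics of increasing expressiveness over Kripke structures, each axiomatized by unfolding and Park induction.}
\label{tab:overview}
\end{table}

\section{Game Logic and Its Proof Calculus}\label{sec:gl}

\subsection{Syntax and Semantics}

Formulas and games are built from propositions $P$ and atomic games $x$, also called \emph{letters}:
\[
\varphi ::= P \mid \neg\varphi \mid \varphi\wedge\varphi \mid \dia{\alpha}\varphi
\qquad\quad
\alpha ::= x \mid {?\varphi} \mid \alpha\cup\alpha \mid \alpha;\alpha \mid \alpha^* \mid \alpha^{\mathrm d}.
\]
The other connectives are defined as usual, with $[\alpha]\varphi=\neg\dia{\alpha}\neg\varphi$ and $\alpha\cap\beta=(\alpha^{\mathrm d}\cup\beta^{\mathrm d})^{\mathrm d}$.
A formula is \emph{modal} if all its games are letters.

A \emph{neighborhood structure} interprets propositions by sets of states and letters by monotone maps on sets of states.
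It is a \emph{Kripke structure} if each letter $x$ is given by a relation, so that $\den{x}(A)$ consists of the states with an $x$-successor in $A$.
Let $\den{\dia\alpha\varphi}=\den\alpha(\den\varphi)$.
Choice is interpreted by union and sequencing by composition, while $\den{?\varphi}(A)=\den\varphi\cap A$ and $\den{\alpha^{\mathrm d}}(A)=\den{\alpha}(A^c)^c$.
Finally, $\den{\alpha^*}(A)$ is the least set $B$ with $A\cup\den\alpha(B)\subseteq B$.

\subsection{Proof Calculus}

Parikh's calculus $\GL$ consists of the propositional tautologies, modus ponens, the axioms
\begin{gather*}
\dia{?\psi}\varphi\leftrightarrow\psi\wedge\varphi
\qquad
\dia{\alpha\cup\beta}\varphi\leftrightarrow\dia\alpha\varphi\vee\dia\beta\varphi
\qquad
\dia{\alpha;\beta}\varphi\leftrightarrow\dia\alpha\dia\beta\varphi
\\
\dia{\alpha^{\mathrm d}}\varphi\leftrightarrow\neg\dia\alpha\neg\varphi
\qquad
\varphi\vee\dia\alpha\dia{\alpha^*}\varphi\to\dia{\alpha^*}\varphi
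\end{gather*}
and the rules of monotonicity and induction
\[
\frac{\varphi\to\psi}{\dia\alpha\varphi\to\dia\alpha\psi}
\qquad\qquad
\frac{\varphi\vee\dia\alpha\psi\to\psi}{\dia{\alpha^*}\varphi\to\psi}.
\]
The calculus $\GLK$ adds, for letters $x$, the normality axioms
\[
\dia x(\varphi\vee\psi)\to\dia x\varphi\vee\dia x\psi
\qquad\qquad
\neg\dia x\bot .
\]
By completeness of basic modal logic, $\GLK$ proves every substitution instance of a modal formula that is valid in Kripke structures.
Induction and monotonicity derive the converse of the unfolding axiom, so $\dia{\alpha^*}\varphi\leftrightarrow\varphi\vee\dia\alpha\dia{\alpha^*}\varphi$ is provable in $\GL$.

\begin{lemma}[Positive Formulas as Games]\label{lem:games}
Let $\chi(X)$ be built from $X$ and formulas without $X$ by $\wedge$, $\vee$, $\dia x$ and $[x]$.
A game, also written $\chi$, can be computed such that $\GL$ proves $\dia\chi\varphi\leftrightarrow\chi(\varphi)$ for all $\varphi$.
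In particular, $\GL$ proves $\zeta\leftrightarrow\chi(\zeta)$ for $\zeta=\dia{\chi^*}\bot$.
\end{lemma}
\begin{proof}
Translate $X$ to $?\top$ and a formula $\psi$ without $X$ to $?\psi;(?\bot)^{\mathrm d}$.
Translate $\vee$ and $\wedge$ to $\cup$ and $\cap$, and $\dia x$ and $[x]$ to prefixing with $x$ and $x^{\mathrm d}$.
\end{proof}

\subsection{Park Structures}

Unprovability is shown with general frames, in which only some sets take part in the formation of fixpoints.

\begin{definition}
Consider a Kripke structure with a Boolean algebra of \emph{admissible} sets that contains the values of all propositions and is closed under all maps $\den x$.
Interpret games on admissible sets as before, except that $\den{\alpha^*}(A)$ is the least \emph{admissible} $B$ with $A\cup\den\alpha(B)\subseteq B$.
The structure is a \emph{Park structure} if all these least sets exist.
\end{definition}

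\begin{lemma}[Soundness]\label{lem:sound}
Every theorem of $\GLK$ holds in every state of every Park structure.
\end{lemma}
\begin{proof}
All games denote monotone maps and all formulas denote admissible sets.
The premise of the induction rule therefore makes $\den\psi$ one of the sets among which $\den{\alpha^*}(\den\varphi)$ is least.
The other cases are immediate.
\end{proof}

\section{Tile Sets as Games}\label{sec:formula}

A \emph{tile set} is a finite set $D$ with a horizontal and a vertical compatibility relation.
A \emph{tiling} of a subset of $\Z^2$ assigns tiles to its points so that neighbors are compatible.
A \emph{periodic tiling} is a tiling of the plane that factors through a torus $\Z_M^2$.

\begin{theorem}[Gurevich and Koryakov {\cite{GK72}}, see also \cite{BGG97}]\label{thm:gk}
No decidable class of tile sets contains all tile sets without a tiling of the plane and no tile set with a periodic tiling.
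\end{theorem}

\subsection{Letters}

The letters do not depend on $D$.
Enumerate the window $W=\{-2,\dots,2\}^2$ as $w_2,\dots,w_{26}$.
The indices $i,j,f,o$ range over $\Z_{27}$, the \emph{colors} $t$ over $\{0,1\}$, the \emph{signs} $\sigma$ over $\{+,-\}$, and the \emph{directions} $m$ over
\[
a=(1,0),\qquad b=(0,1),\qquad c=(-1,-1).
\]
The \emph{first-stage labels} $\lambda$ are $\ex_0,\ex_1,\go_0,\go_1$, and $t(\lambda)$ is the subscript of $\lambda$.
The \emph{second-stage labels} are the triples $(\lambda,f,m)$.
The set $Q$ consists of the five \emph{modes}
\[
\Ex_t=\{\ex_t\},\qquad \Go_t=\{\ex_t,\go_t\}\qquad(t=0,1),\qquad\qquad \Ex=\{\ex_0,\ex_1\}.
\]
There are three kinds of letters, and those of the first two kinds have a vector in $\Z^2$.
\begin{itemize}
\item \emph{Move letters} $m_t$ have the vector $m$.
\item \emph{Choice letters} $\nu_{ij}$ exist for all labels $\nu$ and all $i,j$.
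If $\nu$ is a second-stage label and $i+j\notin\{0,1\}$, then $\nu_{ij}$ is an \emph{escape} and has the vector $w_{i+j}$.
All other choice letters have the vector $0$.
A choice letter with label $\ex_t$ or $\go_t$ is an \emph{$\ex$-letter} or a \emph{$\go$-letter}.
\item \emph{Pointers} $\pi^\sigma_q$ exist for all signs $\sigma$ and modes $q$.
\end{itemize}
The vector $\vc(u)$ of a word $u$ without pointers is the sum of the vectors of its letters.
Let $R_1$ be the set of words $abc$ and $cba$ with arbitrary subscripts.
Let $R_2$ be the set of words consisting of a $\go$-letter followed by a second-stage choice letter that is not an escape.
The set of \emph{closed words} is
\[
U=R_1^{\le5}\,R_2^{\le5},
\]
where $R^{\le k}$ consists of the products of at most $k$ words of $R$, including the empty word $\varepsilon$.
Closed words have vector $0$ and length at most $25$, and their prefixes have vectors in $\{-1,0,1\}^2$.

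\subsection{Two Systems of Equations}

The propositions are the tiles of $D$ and two symbols $\ps$ and $\rt$.
The modal formula $\ok$ says three things.
Exactly one tile holds.
Every move letter has a successor.
Every successor under $a_t$ or $b_t$ carries a horizontally or vertically compatible tile, respectively.

Write $\boxdot_x\varphi$ for $\dia x\varphi\wedge[x]\varphi$, and iterate this notation along words.
For a label $\nu$ and formulas $\varphi_o$, let
\[
\Pick^+_\nu(\varphi_o)_o=\bigvee_i\bigwedge_j\boxdot_{\nu_{ij}}\varphi_{i+j}
\qquad\quad
\Pick^-_\nu(\varphi_o)_o=\bigvee_j\bigwedge_i\boxdot_{\nu_{ij}}\varphi_{i+j}.
\]
The first formula selects a row of letters and the second a column.
Let $\Leaf^+=\neg\ok\wedge\ps$ and $\Leaf^-=\neg\ok\wedge\neg\ps$.
For a family $X=(X_q)_{q\in Q}$ of formulas, define
\begin{align*}
\Opt_{t,m,o}(X)&=
\begin{cases}
\boxdot_{m_t}\bigl(X_{\Go_o}\wedge\bigwedge_{u\in U\setminus\{\varepsilon\}}\boxdot_uX_{\Ex_o}\bigr)&\text{if }o\in\{0,1\}\\
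X_{\Ex}&\text{otherwise}
\end{cases}\\
\Jump^\sigma_\lambda(X)&=\Pick^\sigma_\lambda\Bigl(\bigwedge_m\Pick^\sigma_{(\lambda,f,m)}\bigl(\Opt_{t(\lambda),m,o}(X)\bigr)_o\Bigr)_f\\
\Body^\sigma_q(X)&=\Leaf^\sigma\vee\Bigl(\ok\wedge\bigwedge_{\lambda\in q}\Jump^\sigma_\lambda(X)\Bigr).
\end{align*}
Thus a jump takes two choice letters and then either escapes to mode $\Ex$ or makes a move in the grid.
A move comes with a color $o$, which must also be honored at the end of every closed word.

\begin{lemma}\label{lem:onestep}
From the premises $\neg(X^+_q\wedge X^-_q)$ for all $q$, the calculus $\GL$ derives
\[
\neg\bigl(\Jump^+_\lambda(X^+)\wedge\Jump^-_\lambda(X^-)\bigr)
\quad\text{and}\quad
\neg\bigl(\Body^+_q(X^+)\wedge\Body^-_q(X^-)\bigr).
\]
\end{lemma}
\begin{proof}
From $\neg(\varphi\wedge\psi)$, monotonicity derives $\neg(\dia x\varphi\wedge[x]\psi)$ and hence $\neg(\boxdot_x\varphi\wedge\boxdot_x\psi)$.
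Every row meets every column, and the formulas $\Leaf^+$, $\Leaf^-$ and $\ok$ are pairwise exclusive.
\end{proof}

\begin{definition}
Formulas $I^\sigma_q$ are \emph{separating} in a calculus if it proves, for all $\sigma$ and $q$,
\begin{equation}\label{eq:sep}
\Body^\sigma_q(I^\sigma)\to I^\sigma_q
\qquad\text{and}\qquad
\neg(I^+_q\wedge I^-_q).
\end{equation}
\end{definition}

\subsection{The Formula of a Tile Set}

A repetition has only one recursion variable, whereas each system has five.
The pointers bridge this difference by letting a state certify its mode.
For a single formula $X$, define the family $\Call^\sigma(X)$ and two formulas by
\begin{align*}
\Call^\sigma_q(X)&=\Leaf^\sigma\vee\bigl(\neg\rt\wedge X\wedge\dia{\pi^\sigma_q}(\rt\wedge X)\bigr)\\
\kappa^\sigma(X)&=\Body^\sigma_{\Ex_0}(\Call^\sigma(X))\\
\beta^\sigma(X)&=\neg\rt\wedge\bigvee_{q}\Bigl(\Body^\sigma_q(\Call^\sigma(X))\wedge\bigwedge_{q'\ne q}[\pi^\sigma_{q'}]\kappa^\sigma(X)\Bigr).
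\end{align*}
By Lemma~\ref{lem:games}, $\kappa^\sigma$ and $\beta^\sigma$ can be read as games.
Let $\gamma^\sigma=\kappa^\sigma;(\beta^\sigma)^*;{?\rt}$ and
\[
K^+=\dia{(\gamma^+;\gamma^-)^*}\bot,
\qquad
K^-=\dia{\gamma^-}K^+,
\qquad
\varphi_D=\neg(K^+\wedge K^-).
\]
The formula $\varphi_D$ is computable from $D$, and its repetitions are nested to depth two.

\begin{lemma}[Invariants Suffice]\label{lem:suffice}
The calculus $\GL$ derives $\varphi_D$ from the premises \eqref{eq:sep}.
\end{lemma}
\begin{proof}
Write $J^\sigma$ for $I^\sigma_{\Ex_0}$.
Fix $\sigma$ and let
\[
Y=(\rt\wedge J^{-\sigma})\vee\Bigl(\neg\rt\wedge\bigvee_q\bigl(I^\sigma_q\wedge\bigwedge_{q'\neq q}[\pi^\sigma_{q'}]J^\sigma\bigr)\Bigr).
\]
First derive $\Call^\sigma_q(Y)\to I^\sigma_q$.
The disjunct $\Leaf^\sigma$ implies $\Body^\sigma_q(I^\sigma)$ and thus $I^\sigma_q$.
The other disjunct implies $\dia{\pi^\sigma_q}J^{-\sigma}$ and thus $\neg[\pi^\sigma_q]J^\sigma$.
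It also implies $\neg\rt\wedge Y$, in which now only the disjunct for $q$ can hold.

By monotonicity, $\Body^\sigma_q(\Call^\sigma(Y))\to I^\sigma_q$.
Hence $\kappa^\sigma(Y)\to J^\sigma$ and $\beta^\sigma(Y)\to Y$.
Induction derives $\dia{(\beta^\sigma)^*}(\rt\wedge J^{-\sigma})\to Y$, so $\dia{\gamma^\sigma}J^{-\sigma}\to J^\sigma$.
This holds for both signs, and a second induction gives $K^+\to J^+$.
Then $K^-\to J^-$, and $\varphi_D$ follows from $\neg(J^+\wedge J^-)$.
\end{proof}

\begin{proposition}[Validity]\label{prop:valid}
For every tile set $D$, the formula $\varphi_D$ is valid in all neighborhood structures.
\end{proposition}
\begin{proof}
In a given structure, let fresh propositions $I^\sigma_q$ denote the least simultaneous solution of $X_q=\Body^\sigma_q(X)$.
By Lemma~\ref{lem:onestep}, the set $\Body^+_q(\neg I^-)$ is disjoint from $\Body^-_q(I^-)=I^-_q$.
So the family $\neg I^-$ is a pre-fixpoint of $\Body^+$ and contains $I^+$.
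Thus \eqref{eq:sep} holds in all states, and Lemma~\ref{lem:suffice} applies.
\end{proof}

The invariants in this proof are sets.
The question is when they can be replaced by formulas of game logic.

\section{Provability without a Tiling}\label{sec:provable}

Suppose that $D$ does not tile the plane.
By compactness, there is $N$ such that $D$ does not tile $\{0,\dots,N\}^2$.
Let $d=4N+1$.

For states of a Kripke structure, write $y\equiv_ez$ if they satisfy the same modal formulas of depth at most $e$ in the tiles and the move letters.
There are finitely many classes, and each is defined by a modal formula.
If $y\equiv_{e+1}z$, then every successor of $y$ under a move letter is $\equiv_e$-equivalent to a successor of $z$ under the same letter.
For a set $R$ of words, let $yR$ be the set of states reachable from $y$ along a word of $R$.
Call $y$ \emph{$R$-stable} if $z\equiv_dy$ for all $z\in yR$.

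\subsection{Detecting Defects with Two Colors}

The number of $\equiv_d$-classes is not bounded by any computable function of $D$.
Nevertheless, a single formula detects instability within a constant distance.

\begin{lemma}[Coloring]\label{lem:color}
For every finite set $R$ of words and every modal formula $T_0$, there is a modal formula $T$ with the following properties in all Kripke structures.
If $y$ is $R$-stable, then $T$ and $T_0$ agree at $y$.
Otherwise $T$ is not constant on $yR^{\le5}$.
\end{lemma}
\begin{proof}
Number the $\equiv_d$-classes, and call the elements of $yR$ the successors of $y$.
Let $\mathrm{up}(y)$ and $\mathrm{down}(y)$ be the greatest lengths of successor paths from $y$ along which the class number strictly increases or decreases, respectively.
Both are bounded by the number of classes, so their values are modally definable.
Let $T$ agree with $T_0$ on stable states.
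At an unstable $y$, use the first case that applies.
\begin{enumerate}
\item If $y$ has a stable successor, $T$ holds iff $T_0$ fails at some stable successor.
\item If $\mathrm{up}(y)>0$, then $T$ holds iff $\mathrm{up}(y)$ is odd.
\item If some successor $z$ has $\mathrm{up}(z)>0$, then $T$ fails.
\item Otherwise $T$ holds iff $\mathrm{down}(y)$ is odd.
\end{enumerate}
Say that $y$ is \emph{mixed within $k$} if $T$ is not constant on $yR^{\le k}$.
States of case 1 are mixed within $1$.
In the other cases all successors are unstable.

A state of case 2 with $\mathrm{up}(y)\ge2$ has a successor whose value of $\mathrm{up}$ is one less.
That successor is of case 1, or of case 2 with the opposite value of $T$.
So $y$ is mixed within $2$.
A state of case 3 has a successor that is mixed within $2$, or one of case 2 with $\mathrm{up}=1$, where $T$ holds.
So it is mixed within $3$.
A state of case 4 has $\mathrm{down}(y)>0$ and a successor whose value of $\mathrm{down}$ is one less.
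That successor is of case 1 or 3, or of case 4 with the opposite value of $T$.
So $y$ is mixed within $4$.
Finally, a state of case 2 with $\mathrm{up}(y)=1$ has a successor of case 1, 3 or 4 and is mixed within $5$.
\end{proof}

Apply the lemma to $R_1$ and $\bot$ to obtain $T_1$, and then to $R_2$ and $T_1$ to obtain $T$.
The truth value of $T$ is regarded as a color, with $1$ for true.

\begin{corollary}\label{cor:color}
If $T$ is constant on $yU$, then $y$ is $R_1$-stable and $R_2$-stable.
\end{corollary}
\begin{proof}
For each $z\in yR_1^{\le5}$, the formula $T$ is constant on $zR_2^{\le5}$.
So $z$ is $R_2$-stable and $T$ agrees with $T_1$ at $z$.
Hence $T_1$ is constant on $yR_1^{\le5}$ and $y$ is $R_1$-stable.
\end{proof}

\subsection{Construction of the Invariants}

Let $\Reset_q$ say that $\ok$ holds and that $\ex_t\in q$ for the color $t$ given by $T$.
For a fresh proposition $Z$, write $Z^+=Z$ and $Z^-=\neg Z$, and define modal formulas
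\[
C^{\sigma,0}_q=\top,
\qquad
C^{\sigma,k+1}_q=\Body^\sigma_q(C^{\sigma,k})\wedge(\Reset_q\to Z^\sigma).
\]
By induction, $C^{\sigma,k+1}_q$ implies $C^{\sigma,k}_q$.
The single bit $Z$ will be the recursion variable of the invariant.

\begin{lemma}\label{lem:disjoint}
The formulas $\neg(C^{+,2N+2}_q\wedge C^{-,2N+2}_q)$ are valid in Kripke structures.
\end{lemma}
\begin{proof}
In a Kripke structure, let $B^k_q$ be the set of states that satisfy both $C^{+,k}_q$ and $C^{-,k}_q$.
Let $k\ge1$.
The states of $B^k_q$ satisfy $\ok$, since the two leaf formulas are exclusive, and $\neg\Reset_q$, since $Z^+$ and $Z^-$ are exclusive.
In particular $B^k_{\Ex}=\emptyset$.
Let $G^k$ be the set of all $y$ for which there is a color $t$ with $y\in B^k_{\Go_t}$ and $y(U\setminus\{\varepsilon\})\subseteq B^k_{\Ex_t}$.
For such $y$, the color of all states in $yU$ is $1-t$.
By Corollary~\ref{cor:color}, all states of $G^k$ are $R_1$-stable and $R_2$-stable.

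Let $y\in B^{k+1}_q$, let $\lambda\in q$, and let $m$ be a direction.
Then $y$ satisfies $\Jump^\sigma_\lambda(C^{\sigma,k})$ for both signs.
Intersect the chosen row and column at each of the two stages.
This yields two choice letters $x,x'$, an index $o$, and a state $y'$ reachable from $y$ along $xx'$ that satisfies $\Opt_{t(\lambda),m,o}(C^{\sigma,k})$ for both signs.
Since $B^k_\Ex=\emptyset$, the letter $x'$ is not an escape.
So $y'$ has an $m_{t(\lambda)}$-successor in $G^k$.
If $y\in G^{k+1}$, then $\lambda$ can be taken to be a label $\go_t$.
In that case $xx'\in R_2$ and $y'\equiv_dy$.
Calling successors under $m_0$ or $m_1$ simply $m$-successors, this proves:
\begin{equation}\label{eq:virtual}
\text{for }y\in G^{k+1}\text{, some }y^m\in G^k\text{ is $\equiv_{d-1}$-equivalent to an $m$-successor of }y.
\end{equation}

Assume that $B^{2N+2}_q\ne\emptyset$.
By the previous paragraph there is $y_{0,0}\in G^{2N+1}$.
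For coordinates in $\{0,\dots,N\}$, define $y_{i+1,0}=(y_{i,0})^a$ and $y_{i,j+1}=(y_{i,j})^b$.
All these states satisfy $\ok$ and are $R_1$-stable.
It is shown by induction on $j$ that $y_{i+1,j}$ is $\equiv_e$-equivalent to an $a$-successor of $y_{i,j}$ for $e=d-1-4j$.
For $j=0$ this is \eqref{eq:virtual}.

For the step, write $y=y_{i,j}$ and $z=y_{i+1,j+1}$.
By the induction hypothesis and \eqref{eq:virtual}, $z$ is $\equiv_{e-1}$-equivalent to a state reachable from $y$ along $ab$.
Choose a $c$-successor $w$ of $z$.
It is $\equiv_{e-2}$-equivalent to a state reachable from $y$ along $abc$, so $w\equiv_{e-2}y$ by stability of $y$.
Choose an $a$-successor $z'$ of $y_{i,j+1}$.
By \eqref{eq:virtual}, it is $\equiv_{d-2}$-equivalent to a state reachable from $y$ along $ba$.
Hence it is $\equiv_{e-4}$-equivalent to a state reachable from $w$ along $ba$.
That state is reachable from $z$ along $cba$, so $z'\equiv_{e-4}z$ by stability of $z$.
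This completes the induction.

As $d-1-4N=0$, the tiles of the states $y_{i,j}$ form a tiling of $\{0,\dots,N\}^2$, a contradiction.
\end{proof}

\begin{theorem}[Provability]\label{thm:provable}
If $D$ does not tile the plane, then $\GLK$ proves $\varphi_D$.
\end{theorem}
\begin{proof}
Write $C^\sigma$ for $C^{\sigma,2N+2}$ and let
\[
J^\sigma(Z)=\bigl(T\wedge\Jump^\sigma_{\ex_1}(C^\sigma)\bigr)\vee\bigl(\neg T\wedge\Jump^\sigma_{\ex_0}(C^\sigma)\bigr).
\]
The formula $J^+(Z)$ is positive in $Z$, so Lemma~\ref{lem:games} provides $\zeta$ for which $\zeta\leftrightarrow J^+(\zeta)$ is provable.
Let $I^\sigma_q$ be $C^\sigma_q$ with $\zeta$ substituted for $Z$.
By Lemma~\ref{lem:disjoint}, $\GLK$ proves $\neg(I^+_q\wedge I^-_q)$.
By Lemma~\ref{lem:onestep}, it then proves $\neg(J^+(\zeta)\wedge J^-(\zeta))$.
So $J^\sigma(\zeta)\to\zeta^\sigma$ is provable for both signs, where $\zeta^+=\zeta$ and $\zeta^-=\neg\zeta$.

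It remains to derive the two conjuncts of $I^\sigma_q$ from $\Body^\sigma_q(I^\sigma)$.
The first follows by monotonicity, because $C^{\sigma,2N+2}$ implies $C^{\sigma,2N+1}$.
For the second, $\Body^\sigma_q(I^\sigma)\wedge\Reset_q$ implies $J^\sigma(\zeta)$ and thus $\zeta^\sigma$.
So the formulas $I^\sigma_q$ are separating in $\GLK$, and Lemma~\ref{lem:suffice} applies.
\end{proof}

\section{A Countermodel from a Periodic Tiling}\label{sec:model}

For this section and the next, fix a periodic tiling $\tau:\Z_M^2\to D$.
The countermodel consists of the torus and finitely many infinite rays that converge to its points.
The rays of sign $\sigma$ are well-founded witnesses for the system $\Body^\sigma$.

\subsection{Threads and Types}

The set of \emph{base points} is $H=\Z_M^2\cup\{\star\}$.
For $h\in H$ and a pointer $x$, let $hx=\star$.
For any other letter $x$, let $hx=h+\vc(x)$, where $\star$ is treated as $0$.
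The tile of $h$ is $\tau(h)$, with $\tau(\star)=\tau(0)$.

A \emph{thread} records a pending obligation of a witness.
The threads are
\[
\Watch(t,u),\qquad \Free(\lambda,f),\qquad \Move(m_t,t'),\qquad \Both,\qquad \Root,
\]
where $u$ is a prefix of a closed word.
Some threads \emph{call} a mode.
The thread $\Watch(t,\varepsilon)$ calls $\Go_t$, and $\Watch(t,u)$ calls $\Ex_t$ if $u\in U\setminus\{\varepsilon\}$.
The thread $\Both$ calls $\Ex$, and $\Root$ calls $\Ex_0$.

A \emph{plan} is a function $\rho$ from labels to $\Z_{27}$.
A sign $\sigma$ and a plan $\rho$ \emph{select} the letter $\nu_{ij}$ if $\sigma=+$ and $i=\rho(\nu)$, or $\sigma=-$ and $j=\rho(\nu)$.
Given $\sigma$ and $\rho$, threads have the following transitions.
\begin{itemize}
\item $\Watch(t,u)$ \emph{watches} a letter $x$ and becomes $\Watch(t,ux)$, if $ux$ is a prefix of a closed word.
\item A thread that calls $q$ \emph{leads} each selected letter $\lambda_{ij}$ with $\lambda\in q$ and becomes $\Free(\lambda,i+j)$.
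\item $\Free(\lambda,f)$ \emph{leads} each selected letter $(\lambda,f,m)_{ij}$.
It becomes $\Both$ if the letter is an escape, and $\Move(m_{t(\lambda)},i+j)$ otherwise.
\item $\Move(m_t,t')$ \emph{executes} the letter $m_t$ and becomes $\Watch(t',\varepsilon)$.
\end{itemize}
A \emph{shape} is a singleton set of threads or a set of one of the forms
\[
\{\Watch(t,x),\Free(\go_t,f)\}\ \text{ for a $\go$-letter }x,
\qquad
\{\Watch(t,u),\Move(m_t,t')\}\ \text{ for }u\in R_2 .
\]
For a shape $S$ and a letter $x$, let $Sx$ be the set of results of all transitions of threads of $S$ on $x$.
It is empty or again a shape.
Each shape contains at most one calling thread, and is called \emph{calling} if it contains one.

A \emph{type over $h$} is a tuple $v=(\sigma,h,S,\rho)$ such that $h=\star$ iff $S=\{\Root\}$.
A letter $x$ is \emph{active} for $v$ in two cases, each of which determines a next sign $\sigma'$ and a next shape $S'$.
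\begin{itemize}
\item If $x$ is not a pointer and $Sx\neq\emptyset$, then $\sigma'=\sigma$ and $S'=Sx$.
\item If $x=\pi^\sigma_{q'}$ and $S\ne\{\Root\}$ contains a thread that calls a mode $q$, then $S'=\{\Root\}$.
The next sign is $\sigma'=-\sigma$ for $q'=q$, and $\sigma'=\sigma$ otherwise.
\end{itemize}
The types $(\sigma',hx,S',\rho')$, for \emph{all} plans $\rho'$, are then the \emph{$x$-successor types} of $v$.

\subsection{The Structure}

The states of $\mathcal M$ are the base points and the pairs $(v,r)$ of a type $v$ and a \emph{rank} $r\in\mathbb N$.
The states \emph{over} $h$ are $h$ and the pairs $(v,r)$ with $v$ over $h$.
If $x$ is active for $v$, then the $x$-successors of $(v,r+1)$ are the states $(v',r)$ for all $x$-successor types $v'$ of $v$.
In all other cases, a state over $h$ has the single $x$-successor $hx$.

The proposition $\rt$ holds exactly over $\star$.
A base point $h$ and the states of rank at least $30$ over $h$ carry the tile of $h$, and the other states carry no tile.
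The proposition $\ps$ holds exactly at the states of sign $+$ and rank at most $30$.
All states of rank above $30$ satisfy $\ok$.
So a state $(v,r)$ of sign $\sigma$ satisfies $\Leaf^\sigma$, or it satisfies $\ok$ and has $r\ge30$.

A set $A$ is \emph{admissible} if, for each $h$, all but finitely many states over $h$ agree with $h$ on membership in $A$.
The admissible sets form a Boolean algebra that contains the values of the propositions.
It is closed under $\den x$, because the $x$-successors of a state of rank $r\geq1$ over $h$ lie over $hx$ and are either $hx$ or of rank $r-1$.
Adding or removing a state $(v,r)$ preserves admissibility.

\begin{proposition}\label{prop:refute}
If $\mathcal M$ is a Park structure, then $\varphi_D$ is false at $\star$.
\end{proposition}
\begin{proof}
Let $X^\sigma=\dia{(\beta^\sigma)^*}(\rt\wedge K^{-\sigma})$.
By unfolding and Lemma~\ref{lem:sound}, the formulas
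\[
K^\sigma\leftrightarrow\kappa^\sigma(X^\sigma),
\qquad
\rt\wedge K^{-\sigma}\to X^\sigma,
\qquad
\beta^\sigma(X^\sigma)\to X^\sigma
\]
hold everywhere.
The following claim is proved by induction on $r$.
\emph{If $v$ has sign $\sigma$ and its shape contains a thread that calls $q$, then $(v,r)$ satisfies $\Body^\sigma_q(\Call^\sigma(X^\sigma))$.
Unless this thread is $\Root$, it also satisfies $\Call^\sigma_q(X^\sigma)$.}

This is clear if $\Leaf^\sigma$ holds.
Otherwise $\ok$ holds and $r\geq30$.
For $\lambda\in q$, verify $\Jump^\sigma_\lambda(\Call^\sigma(X^\sigma))$ by choosing, at each stage, the row or column selected by the plan of the current state.
All successors under a first-stage letter chosen in this way contain the corresponding $\Free$ thread.
After the second stage they contain $\Both$, or a thread $\Move(m_t,o)$.
The latter becomes $\Watch(o,\varepsilon)$ along $m_t$, and then $\Watch(o,u)$ along each $u\in U$.
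These paths have length at most $28$, so they do not reach a base point.
The threads call exactly the modes required by $\Opt$, and the induction hypothesis applies.
This proves the first assertion, which for $\Root$ says that $K^\sigma$ holds.

For the second assertion, note that $\rt$ fails.
For $q'\ne q$, the $\pi^\sigma_{q'}$-successors have sign $\sigma$ and shape $\{\Root\}$, so they satisfy $K^\sigma$.
Hence $\beta^\sigma(X^\sigma)$ holds, and so does $X^\sigma$.
The $\pi^\sigma_q$-successors satisfy $\rt\wedge K^{-\sigma}$ and thus $\rt\wedge X^\sigma$.
This proves $\Call^\sigma_q(X^\sigma)$.

By the claim, each of $K^+$ and $K^-$ holds at infinitely many states over $\star$.
Both denote admissible sets, so both hold at $\star$.
\end{proof}

\section{Existence of Admissible Fixpoints}\label{sec:fixpoints}

This section shows that $\mathcal M$ is a Park structure.
A missing least fixpoint would let a game follow two converging rays forever while telling them apart.
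Such a pursuit is shown to be impossible.

\emph{Terms} are built from modalities $\dia x$ and $[x]$ and from tests $X\mapsto A\cap X$ and $X\mapsto A\cup X$ with admissible $A$, using $\cup$, $\cap$, sequential composition and the loops $\beta^*$ and $\beta^\times$.
Here $\beta^*(X)$ is the least admissible $Y\supseteq X\cup\beta(Y)$, and $\beta^\times(X)$ is the greatest admissible $Y\subseteq X\cap\beta(Y)$.
A term is \emph{defined} if these sets exist for all its loops and all admissible $X$.
Defined terms are monotone, and the values of their loops are fixpoints.
Pushing duals inward turns each game into a term once its tests are evaluated.
By induction and duality, it therefore suffices to prove the following.

\begin{proposition}\label{prop:lfp}
For every defined term $\alpha$ and admissible set $A$, there is a least admissible $P$ with $A\cup\alpha(P)\subseteq P$.
\end{proposition}

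Fix $\alpha$ and $A$.
Below, $P$ ranges over these admissible pre-fixpoints and $P_\infty$ is their intersection.
Let $H^\circ$ be the set of base points over which $P_\infty$ omits only finitely many states.
Every $P$ contains $H^\circ$.
Let $Y_0$ consist of $A$ and all states of $P_\infty$ over points of $H^\circ$, and let $Y_{k+1}=Y_k\cup\alpha(Y_k)$.
These sets are admissible and contained in $P_\infty$.
If $\bigcup_kY_k$ has only finitely many states over each $h\notin H^\circ$, then the sequence stabilizes, and its limit is the least pre-fixpoint.
So assume for a contradiction that
\begin{equation}\label{eq:assume}
\text{over some $h$, infinitely many states lie in $\textstyle\bigcup_kY_k$ and infinitely many lie outside $P_\infty$.}
\end{equation}

\subsection{Configurations and Plays}

A \emph{position} is an occurrence of a subterm in $\alpha^*$.
The top position is $s_0$.
Every other position $p$ has a \emph{continuation} $\cont(p)$.
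The operand of a loop continues with the loop.
The operands of $\cup$ and $\cap$ inherit the continuation of their parent.
In $\beta;\beta'$, the continuation of $\beta$ is $\beta'$, and $\beta'$ inherits that of the parent.

Positions form a graph.
There are edges from $\cup$, $\cap$ and loops to their operands, and from $\beta;\beta'$ to $\beta$.
There is an edge from $p$ to $\cont(p)$ if $p$ is a test, a modality or a loop other than $s_0$.
Edges that leave a modality are \emph{steps}, and the others are \emph{silent}.
The \emph{body} of a loop $s$ consists of the positions strictly inside it.
A path can leave the body of $s$ only through $s$.

Let $\val(s_0,X)=X$ and $\val(p,X)=p(\val(\cont(p),X))$, and put
\[
\Low(p)=\bigcup_k\val(p,Y_k)\ \subseteq\ \Up(p)=\bigcap_P\val(p,P).
\]
Let $\Pos(p)$ be the set of types $v$ with $(v,r)\in\Low(p)$ for infinitely many $r$.
Let $\Neg(p)$ be the set of types $v$ with $(v,r)\notin\Up(p)$ for infinitely many $r$.
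A \emph{configuration} at $p$ over $h$ is a pair $(v,v')\in\Pos(p)\times\Neg(p)$ of types over $h$.
Its two \emph{sides} are the lower side $v$ and the upper side $v'$.
By \eqref{eq:assume}, there is a configuration at $s_0$.
Two configurations at the same position and over the same base point can be \emph{crossed}: the lower side of one and the upper side of the other again form a configuration.

\begin{lemma}\label{lem:silent}
If $(v,v')$ is a configuration at $p$, then there is a silent path from $p$ to a modality such that $(v,v')$ is a configuration at all positions of the path.
\end{lemma}
\begin{proof}
Take $y=(v,r)\in\Low(p)$ and $y'=(v',r')\notin\Up(p)$ with ranks so large that $y$ and $y'$ agree on $Y_0$ and on the sets in the tests of $\alpha$.
Call a position $p'$ \emph{critical} if $y\in\Low(p')$ and $y'\notin\Up(p')$.
It suffices to find a silent path of critical positions from $p$ to a modality.
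Indeed, there are only finitely many simple paths, so one of them serves for arbitrarily large $r$ and $r'$.

\emph{Claim.}
Let $\beta\neq s_0$ be a position, and let $X\subseteq\val(\cont(\beta),Y_k)$ and $X'\supseteq\val(\cont(\beta),P)$ be admissible.
Suppose that $y\in\beta(X)$ and $y'\notin\beta(X')$.
Then a silent critical path leads from $\beta$ to a modality, or else $y\in X$ and $y'\notin X'$ and such a path leads from $\beta$ to $\cont(\beta)$.

The position $\beta$ is critical by monotonicity.
The claim is proved by induction on $\beta$.
It is trivial for modalities, and holds for tests because $y$ and $y'$ agree on them.
For $\cup$ and $\cap$, one operand satisfies the hypothesis.
For $\beta_1;\beta_2$, apply the claim to $\beta_1$ with the sets $\beta_2(X)$ and $\beta_2(X')$, and then to $\beta_2$.

Let $\beta=\delta^*$.
Then $y'\notin X'$, so the second alternative holds if $y\in X$.
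Otherwise $Y=\delta^*(X)\setminus\{y\}$ is admissible and contains $X$, but is not a pre-fixpoint.
Hence $y\in\delta(Y)$.
Also $y'\notin\delta(\delta^*(X'))$.
Apply the claim to $\delta$ with the sets $Y$ and $\delta^*(X')$.
Since $y\notin Y$, the path ends in a modality.
The case $\delta^\times$ is dual, with $\delta^\times(X')\cup\{y'\}$ in the role of $Y$.
This proves the claim.

Repeated use of the claim along $p,\cont(p),\cont(\cont(p)),\dots$ leads to a modality or to $s_0$.
At $s_0$, there is $P$ with $y'\notin P$.
Then $y'\notin Y_0$ and so $y\notin Y_0$.
Thus $y\in\alpha(Y_k)\setminus Y_k$ for some $k$, while $y'\notin\alpha(P)$.
The claim for $\alpha$, with the sets $Y_k$ and $P$, now gives a path to a modality.
\end{proof}

\begin{lemma}\label{lem:step}
Let $(v,v')$ be a configuration at a modality $p$ with letter $x$.
Then $x$ is active on both sides.
Moreover, some $x$-successor type of one side forms a configuration at $\cont(p)$ with every $x$-successor type of the other side.
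\end{lemma}
\begin{proof}
Let $p=\dia x$, let $p'=\cont(p)$, and let $h$ be the base point.
Every state of $\Low(p)$ has an $x$-successor in $\Low(p')$, and no state outside $\Up(p)$ has an $x$-successor in $\Up(p')$.
If $x$ is inactive for $v$, then $hx$ lies in some admissible set $\val(p',Y_k)\subseteq\Up(p')$.
This set contains all $x$-successors of $(v',r)$ for large $r$, contradicting $v'\in\Neg(p)$.
If $x$ is inactive for $v'$, then $hx$ lies outside some admissible set $\val(p',P)\supseteq\Low(p')$.
This set omits all $x$-successors of $(v,r)$ for large $r$, contradicting $v\in\Pos(p)$.
So $x$ is active on both sides.
Some successor type of $v$ is then in $\Pos(p')$, and all successor types of $v'$ are in $\Neg(p')$.
For $[x]$, exchange the roles of the sides.
\end{proof}

Alternating Lemmas~\ref{lem:silent} and~\ref{lem:step} extends every configuration to an infinite \emph{play}, which \emph{reads} the letters of its steps.
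The plans are chosen by a player called \emph{Evader}.
He has no control over the letters.
But after each step he is told the plan of one side and chooses the plan of the other.
Three observations are used repeatedly.
\begin{itemize}
\item[(O1)] Escapes and $\ex$-letters are never watched.
They can be read only if both sides lead them, and then both sides obtain the same singleton shape.
\item[(O2)] An infinite play reads infinitely many letters that are pointers, escapes, or executed by the lower side.
This is because a $\Watch$ thread reads at most $25$ letters, and only these three kinds of letters create $\Root$, $\Both$ or a new $\Watch$ thread.
\item[(O3)] If a letter creates a $\Move$ thread that is executed in the next step, then both sides led that letter, and they have the same $\Move$ thread.
Indeed, a side that only watched a second-stage letter has no active move letter.
\end{itemize}

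Suppose that the two sides have opposite signs.
Then no pointer is active on both sides, so the signs never change.
After each step, Evader can make the sum $F=\rho+\rho'$ of the two plans equal to any function he likes.
A letter $\nu_{ij}$ that both sides lead satisfies $i+j=F(\nu)$.
An \emph{opening} consists of a position, a base point and two shapes for which there are configurations with every sum $F$.
Thus each step results in an opening.
An opening \emph{of shape $S$} has the shape $S$ on both sides.

\begin{lemma}\label{lem:start}
For some choice of opposite signs on the two sides, there is an opening of shape $\{\Watch(t,\varepsilon)\}$.
\end{lemma}
\begin{proof}
Start from any configuration.
While the signs are equal, let Evader choose a plan that differs from the other plan at every label.
After the first step, no letter is then led by both sides.
By (O1)--(O3), a pointer is eventually read, and both shapes become $\{\Root\}$.
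The next letter must be led by both sides, so the signs are now opposite.

Once the signs are opposite, let Evader always choose $F=0$.
After one further step, no escapes or pointers are read.
By (O2) and (O3), both sides eventually execute the same $\Move$ thread.
\end{proof}

Fix these signs from now on, and keep in $\Pos(p)$ and $\Neg(p)$ only the types of the respective sign that lie over the torus.

\subsection{What a Loop Can Distinguish}

A loop $s$ \emph{covers} a shape $S$ at $h$ if there is a configuration at $s$ over $h$ with the shape $S$ on both sides.
It \emph{misses} the color $t$ at $h$ on the lower side if no type over $h$ in $\Pos(s)$ contains a thread $\Watch(t,\cdot)$.
The upper side is treated in the same way with $\Neg(s)$.

\begin{lemma}[Covering]\label{lem:cover}
Let $s$ be a loop and $h$ a point of the torus.
\begin{enumerate}
\item The loop $s$ covers at most one shape of the form $\{\Free(\lambda,f)\}$ at $h$.
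\item If $s$ covers $\{\Both\}$ at $h$, then all types over $h$ in $\Pos(s)\cup\Neg(s)$ have calling shapes, and $s$ misses some color at $h$ on some side.
\end{enumerate}
\end{lemma}
\begin{proof}
Distinct $\Free$ threads lead disjoint sets of letters.
Apart from pointers, $\Both$ has only $\ex$-letters, and these are inactive for shapes that are not calling.
Crossing would thus give a configuration without a common active letter if the first statement or the first half of the second failed.

For the second half, it suffices to show that there is no configuration with two calling shapes, one containing a thread $\Watch(0,\cdot)$ and the other a thread $\Watch(1,\cdot)$.
For if $\Pos(s)$ contains both colors over $h$, then $\Neg(s)$ contains neither.

Consider a play from such a configuration.
Each side retains its $\Watch$ thread until an $\ex$-letter or an escape is read or a $\Move$ thread is executed, and one of these events must happen.
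Up to then, all letters that a side can lead or execute are indexed by its own color.
So no letter is led or executed by both sides.
By (O1) and (O3), the event is the execution, in the very first step, of a $\Move$ thread on one side.
The other side watches this move letter.
Both shapes are now single $\Watch$ threads whose words consist of move letters, with lengths congruent to $0$ and $1$ modulo $3$.
As long as move letters are read, the lengths remain incongruent.
So one side is always in the middle of a word of $R_1$ and has only move letters active.
The play therefore reads only move letters and ends after at most $15$ steps, which is impossible.
\end{proof}

This determines how Evader avoids a loop $s$.
For a direction $m$, define $\opt_s(h,m)\in\Z_{27}$ as follows.
If $s$ fails to cover $\{\Both\}$ at some point $h+w_o$ of the window, choose such an $o$.
Otherwise choose a color that $s$ misses at $h+m$.
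A sum $F$ is \emph{$s$-directed at $h$} if $F(\lambda,f,m)=\opt_s(h,m)$ for all second-stage labels.

A \emph{guard} for $s$ consists of a point $h$, a color $t$ and a side, called the \emph{guarded side}.
It is required that $s$ covers $\{\Both\}$ throughout $h+\{-1,0,1\}^2$ and misses $t$ at $h$ on this side.
A configuration or opening is \emph{guarded} if the shape on the guarded side contains a thread $\Watch(t,u)$ and the base point is $h+\vc(u)$.

No guarded configuration is at $s$.
Indeed, if $u\in U$, then the base point is $h$ and $s$ misses $t$.
If $u\notin U$, then the shape is not calling and Lemma~\ref{lem:cover} applies.
This is where the torus is used: \emph{closed words return to the same base point}.
Moreover, a play remains guarded until it reads an $\ex$-letter or an escape, or the guarded side executes a $\Move$ thread.
One of these events happens within $26$ steps.

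An opening over $h$ is \emph{$s$-good} in either of two cases:
\begin{itemize}
\item it has shape $\{\Both\}$, and $s$ does not cover $\{\Both\}$ at $h$;
\item it has shape $\{\Watch(t,\varepsilon)\}$, and $h$ and $t$ belong to a guard for $s$.
\end{itemize}
Such an opening is never at $s$.
Suppose both sides lead a second-stage letter over $h$ with a sum that is $s$-directed at $h$.
If the letter is an escape, the result is $s$-good.
Otherwise $s$ covers $\{\Both\}$ throughout $h+W$, and executing the new $\Move$ thread gives an $s$-good opening.

\begin{lemma}[Staying]\label{lem:stay}
From each of the following openings in the body of $s$, Evader can reach an $s$-good opening by a play that has at least one step and stays in the body of $s$:
\begin{enumerate}
\item an opening of shape $\{\Free(\lambda,f)\}$, if $s$ does not cover this shape at its base point;
\item a guarded opening without a $\Move$ thread on the guarded side;
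\item an $s$-good opening.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to avoid $s$.

(1) Let $h$ be the base point and choose a sum that is $s$-directed at $h$.
The next letter is led by both sides.
If it is an escape, the result is $s$-good.
Otherwise both shapes consist of the same $\Move$ thread, and $s$ covers $\{\Both\}$ at $h$.
By Lemma~\ref{lem:cover}, $s$ does not cover this shape.
The next step executes the thread.

(2) Let $h$ be the point of the guard and always choose sums that are $s$-directed at $h$.
The play avoids $s$ while it is guarded.
If it reads an $\ex$-letter, it reaches an opening of some shape $\{\Free(\lambda,f)\}$ over $h$.
By Lemma~\ref{lem:cover}, $s$ does not cover this shape, so (1) applies.
If it reads an escape or executes a $\Move$ thread on the guarded side, the result is $s$-good by (O1) and (O3).

(3) For the shape $\{\Watch(t,\varepsilon)\}$, use (2).
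For $\{\Both\}$, choose $F(\ex_0)$ and $F(\ex_1)$ so that $s$ covers neither of the two resulting $\Free$ shapes.
Then (1) applies after one step.
\end{proof}

\subsection{Descending into Inner Loops}

A play that avoids $s$ forever must be trapped in an inner loop.
The next lemma lets Evader turn his attention to that loop.

\begin{lemma}[Descent]\label{lem:descent}
If the body of a loop $s$ contains an $s$-good opening, then it contains a loop $s'$ whose body contains an $s'$-good opening.
\end{lemma}
\begin{proof}
Partition the body of $s$ into \emph{blocks}.
Each maximal loop in it forms a block together with its body, and every other position is a block of its own.
The edges between distinct blocks form an acyclic graph, and only the blocks of loops contain cycles.
Among the blocks that contain an $s$-good opening, choose one, $\mathcal B$, from which no other such block is reachable in the body of $s$.
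By Lemma~\ref{lem:stay}(3), $\mathcal B$ consists of a loop $s'$ and its body.

Call a position \emph{reached} if there is a path to it from $\mathcal B$ inside the body of $s$, possibly empty.
By the choice of $\mathcal B$,
\begin{equation}\label{eq:confine}
\text{every reached opening to which Lemma~\ref{lem:stay} applies for $s$ lies in $\mathcal B$.}
\end{equation}
Call a reached opening of shape $\{\Free(\lambda,f)\}$ \emph{clear} if neither $s$ nor $s'$ covers this shape at its base point.
By \eqref{eq:confine}, a clear opening lies in the body of $s'$, and Lemma~\ref{lem:stay}(1) for $s'$ finishes the proof.

Take an $s$-good opening in $\mathcal B$, over the point $h$.
If its shape is $\{\Both\}$, then Lemma~\ref{lem:cover}(1) lets Evader choose $F(\ex_0)$ and $F(\ex_1)$ so that the next opening is clear.
So assume that its shape is $\{\Watch(t,\varepsilon)\}$, and fix its guard.
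Note that $s$ covers no shape $\{\Free(\lambda,f)\}$ at $h$.
Choose $f^*$ such that $s'$ does not cover $\{\Free(\ex_t,f^*)\}$ at $h$.
From now on, Evader sets $F(\ex_t)=f^*$ in every opening.

\smallskip\noindent\emph{Plain configurations.}
Call a guarded configuration or opening \emph{plain} if
\begin{itemize}
\item the word of the $\Watch$ thread on the guarded side is not empty,
\item any $\Free$ thread on the guarded side is absent from the other side, and
\item no move letter is active on the other side if the guarded side has a $\Move$ thread.
\end{itemize}
In a plain configuration, no escape can be read and the guarded side cannot execute a $\Move$ thread.
It cannot lead a $\go$-letter either.
If it leads a second-stage letter, the other side only watches that letter and then has no active move letter.
So the play remains plain until it reads an $\ex$-letter.
This gives an opening of shape $\{\Free(\ex_t,f)\}$ over $h$, without a visit to $s$.
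That opening is clear if Evader chose the last sum, or if $s'$ covers $\{\Both\}$ at $h$.
Hence the proof is finished by any of the following at a reached position:
\begin{itemize}
\item[(P1)] a plain opening;
\item[(P2)] a plain configuration whose shapes are not calling, since its first letter is not an $\ex$-letter;
\item[(P3)] any plain configuration, provided that $s'$ covers $\{\Both\}$ at $h$.
\end{itemize}

\smallskip\noindent\emph{First step.}
Let $\Phi$ be the set of $f$ for which there is a configuration at $s'$ over $h$ with both shapes of the form $\{\Watch(t,\cdot),\Free(\go_t,f)\}$.
If $\Phi$ has two elements, then crossing gives (P2) at $s'$.
Otherwise Evader chooses $F(\go_t)\notin\Phi$ in the $s$-good opening.
If the next letter is an $\ex$-letter, the resulting opening is clear.
If it is not led by both sides, (P1) results.
In the remaining case, it is a $\go$-letter $x$ led by both sides.
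The result is a guarded opening of shape $\{\Watch(t,x),\Free(\go_t,f)\}$ with $f\notin\Phi$.
It lies in $\mathcal B$ by \eqref{eq:confine}, and $s'$ does not cover its shape.
So it lies in the body of $s'$.

\smallskip\noindent\emph{Second step.}
Evader now chooses a sum that is $s'$-directed at $h$.
The silent path avoids $s'$, so the next step ends in $\mathcal B$.
If its letter is not led by both sides, (P1) results.
If it is an escape, the result is $s'$-good and hence lies in the body of $s'$.
Otherwise the result is an opening of some shape $S=\{\Watch(t,u),\Move(m_t,t')\}$, and $s'$ covers $\{\Both\}$ at $h$.

\smallskip\noindent\emph{Third step.}
Suppose that $s'$ covers $S$ at $h$.
Crossing gives a configuration at $s'$ with the shape $S$ on the guarded side and $\{\Both\}$ on the other, which is (P3).
If $s'$ does not cover $S$ at $h$, then the opening lies in the body of $s'$, and the next step again ends in $\mathcal B$.
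An $\ex$-letter gives a clear opening, and a $\go$-letter gives (P1).
The only other active letter is $m_t$.
It gives an $s'$-good opening, which lies in the body of $s'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lfp}]
Add an auxiliary position $s_*$ without edges, and regard it as a loop whose body consists of all the other positions.
Let $\Pos(s_*)$ and $\Neg(s_*)$ consist of the types of shape $\{\Both\}$ with the respective sign.
The conclusions of Lemma~\ref{lem:cover} hold for $s_*$, and no play visits $s_*$.
So the proofs of Lemmas~\ref{lem:stay} and~\ref{lem:descent} apply to $s=s_*$.
The opening from Lemma~\ref{lem:start} is $s_*$-good.
Repeated use of Lemma~\ref{lem:descent} now yields an infinite chain of strictly nested loops in the finite term $\alpha^*$.
This contradiction refutes \eqref{eq:assume}.
\end{proof}

\begin{theorem}[Unprovability]\label{thm:unprovable}
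If $D$ has a periodic tiling, then $\GLK$ does not prove $\varphi_D$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:lfp}, $\mathcal M$ is a Park structure.
Proposition~\ref{prop:refute} and Lemma~\ref{lem:sound} give the claim.
\end{proof}

\section{Undecidability}\label{sec:main}

\begin{theorem}[Undecidability of Provability]\label{thm:main}
The set of theorems of $\GLK$ is undecidable.
It remains undecidable for a fixed finite set of atomic games and for inputs that are valid in all neighborhood structures and have repetitions nested to depth two.
\end{theorem}
\begin{proof}
The formulas $\varphi_D$ have the stated form by their definition and Proposition~\ref{prop:valid}.
By Theorems~\ref{thm:provable} and~\ref{thm:unprovable}, the class of all $D$ for which $\GLK$ proves $\varphi_D$ contains every tile set without a tiling and no tile set with a periodic tiling.
By Theorem~\ref{thm:gk}, this class is undecidable.
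\end{proof}

Following \cite{AP25}, an \emph{equivalence} of two calculi is a pair of translations that preserve provability and whose composites are provably equivalent to the identity.

\begin{corollary}\label{cor:consequences}
\leavevmode
\begin{enumerate}
\item The set of valid formulas that $\GLK$ does not prove is not recursively enumerable.
This holds for validity in Kripke structures and in neighborhood structures.
\item No computable function of a theorem of $\GLK$ bounds the size of its shortest proof.
\item There is no equivalence by computable translations between $\GLK$ and a calculus with a decidable set of theorems, such as Kozen's calculus for the modal $\mu$-calculus.
\end{enumerate}
\end{corollary}
\begin{proof}
All $\varphi_D$ are valid, and the theorems of $\GLK$ are recursively enumerable.
So an enumeration as in (1) would decide the provability of $\varphi_D$.
A bound as in (2) would decide provability by a finite search, as there are finitely many proofs of each size up to the renaming of symbols.
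Under an equivalence, a formula is provable iff its translation is, so (3) follows as well.
\end{proof}

The tile set with one tile that is compatible with itself has a periodic tiling.
Its formula is valid in all neighborhood structures and unprovable in $\GLK$, and hence in $\GL$.
Thus both calculi are incomplete for their intended semantics.

\section{Related Work}\label{sec:related}

Game logic and its calculus are due to Parikh \cite{Par83}, and Pauly and Parikh \cite{PP03} survey the area.
The completeness argument of Enqvist et al.\ \cite{EHKMV19} was invalidated by Kloibhofer \cite{Klo23}, who lists the completeness of game logic as open.
Cyclic proofs for game logic over Kripke structures were studied by Hoexum \cite{Hoe22}.
Abou El Wafa and Platzer obtained completeness with sabotage \cite{AP24} and equivalence with the $\mu$-calculus in the first-order case \cite{AP25}.
Both extensions supply memory that persists across the rounds of a loop, and the present reduction exploits the absence of such memory.

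Santocanale and Venema \cite{SV10} proved Park induction complete for a class of flat fixpoint logics and added further axioms for the general flat case.
Least fixpoints among admissible sets go back to the duality theory of Ambler, Kwiatkowska and Measor \cite{AKM95}.
Berardi and Tatsuta \cite{BT19} used a Henkin model to separate explicit induction from cyclic proofs.
Their Hydra example and Kloibhofer's sequent \cite{Klo23} both involve two traces that can descend from either of two predecessors, a pattern that the pointers in $\varphi_D$ also use.

The strictness of the variable hierarchy, and with it the separation of game logic from the $\mu$-calculus, was proved by Berwanger, Gr\"adel and Lenzi \cite{BGL07} through a game of cops and robber.
The strategy of Evader is in the spirit of that argument.
Here it is used to construct a model of the calculus.
Lemma~\ref{lem:color} is a color reduction of the kind introduced by Cole and Vishkin \cite{CV86}.

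Undecidability of inductive theories is known for action lattices \cite{Kuz19} and for semirings with fixpoints \cite{DDK25}.
In those settings the equational theory of the intended models is already undecidable.
For game logic that theory is decidable, and the undecidability comes only from the invariants available to the induction rule.

\section{Conclusion}

Unfolding and Park induction give decidable sets of theorems for dynamic logic and for the modal $\mu$-calculus.
For game logic with relational atomic games, which lies between the two, they give an undecidable one.
Whether a valid formula has a proof depends on whether its invariant can store a bit in the states it visits, and this question encodes the domino problem.

Two questions remain.
The first is whether $\GL$ is undecidable without the normality axioms.
The countermodel applies to $\GL$ as it stands, but the invariants of Section~\ref{sec:provable} rely on selecting individual successors.
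The second is how few atomic games suffice, since no attempt was made to minimize their number.

\begin{thebibliography}{99}

\bibitem{AP24} N.~Abou El Wafa and A.~Platzer. Complete game logic with sabotage. In \emph{LICS}, 2024. arXiv:2404.09873.

\bibitem{AP25} N.~Abou El Wafa and A.~Platzer. Differential equations as fixpoints and games. arXiv preprint, 2025.

\bibitem{AKM95} S.~Ambler, M.~Kwiatkowska, and N.~Measor. Duality and the completeness of the modal $\mu$-calculus. \emph{Theoretical Computer Science} 151(1), 1995.

\bibitem{BT19} S.~Berardi and M.~Tatsuta. Classical system of Martin-L\"of's inductive definitions is not equivalent to cyclic proofs. \emph{Logical Methods in Computer Science} 15(3), 2019.

\bibitem{BGL07} D.~Berwanger, E.~Gr\"adel, and G.~Lenzi. The variable hierarchy of the $\mu$-calculus is strict. \emph{Theory of Computing Systems} 40(4), 2007.

\bibitem{BGG97} E.~B\"orger, E.~Gr\"adel, and Y.~Gurevich. \emph{The Classical Decision Problem}. Springer, 1997.

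\bibitem{CV86} R.~Cole and U.~Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Information and Control} 70(1), 1986.

\bibitem{DDK25} A.~Das, A.~De, and S.~L. Kuznetsov. Undecidability of theories of semirings with fixed points. arXiv:2512.19401, 2025.

\bibitem{EHKMV19} S.~Enqvist, H.~H. Hansen, C.~Kupke, J.~Marti, and Y.~Venema. Completeness for game logic. In \emph{LICS}, 2019. arXiv:1904.07691.

\bibitem{FL79} M.~J. Fischer and R.~E. Ladner. Propositional dynamic logic of regular programs. \emph{Journal of Computer and System Sciences} 18(2), 1979.

\bibitem{GK72} Yu.~Sh. Gurevich and I.~O. Koryakov. A remark on Berger's paper on the domino problem. \emph{Siberian Mathematical Journal} 13(2):319--321, 1972.

\bibitem{Hoe22} E.~S. Hoexum. \emph{Completeness over Kripke models of a cyclic proof system for game logic}. Master's thesis, University of Groningen, 2022.

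\bibitem{Klo23} J.~Kloibhofer. A note on the incompleteness of Afshari \& Leigh's system Clo. arXiv:2307.06846, 2023.

\bibitem{Koz83} D.~Kozen. Results on the propositional $\mu$-calculus. \emph{Theoretical Computer Science} 27(3), 1983.

\bibitem{KP81} D.~Kozen and R.~Parikh. An elementary proof of the completeness of PDL. \emph{Theoretical Computer Science} 14(1), 1981.

\bibitem{Kuz19} S.~L. Kuznetsov. The logic of action lattices is undecidable. In \emph{LICS}, 2019.

\bibitem{Par83} R.~Parikh. Propositional game logic. In \emph{FOCS}, 1983.

\bibitem{PP03} M.~Pauly and R.~Parikh. Game logic -- an overview. \emph{Studia Logica} 75(2):165--182, 2003.

\bibitem{Pla15} A.~Platzer. Differential game logic. \emph{ACM Transactions on Computational Logic} 17(1), 2015.

\bibitem{SV10} L.~Santocanale and Y.~Venema. Completeness for flat modal fixpoint logics. \emph{Annals of Pure and Applied Logic} 162(1), 2010.

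\bibitem{SE89} R.~S. Streett and E.~A. Emerson. An automata theoretic decision procedure for the propositional mu-calculus. \emph{Information and Computation} 81(3), 1989.

\bibitem{Wal00} I.~Walukiewicz. Completeness of Kozen's axiomatisation of the propositional $\mu$-calculus. \emph{Information and Computation} 157(1--2), 2000.

\end{thebibliography}

\end{document}
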